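\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{rema}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\be}{\mathbf e}
\newcommand{\su}{\mathsf u}
\DeclareMathOperator{\act}{act}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diff}{Diff}

\begin{document}

\title[Pseudo-rotations of projective spaces]{On pseudo-rotations of projective spaces\\ with generic rotation vector}
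\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $n$ and a Baire generic $\alpha\in\T^n$, each real-analytic or Gevrey Hamiltonian pseudo-rotation of $\CP^n$ with rotation vector $\alpha$ is a $C^\infty$-limit of symplectic conjugates of the linear rotation $R_\alpha$. The torus actions are constructed from the dynamics. As a corollary, a simply connected symplectic manifold with the classical and quantum cohomology of $\CP^n$ that carries such a pseudo-rotation is symplectomorphic to $\CP^n$. For $C^\infty$ pseudo-rotations we obtain the same approximation on $\CP^2$, and approximation by maps of finite order in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}
Let $\T=\R/\Z$, and give $\CP^n$ the Fubini--Study form for which a line has area $1$. The \emph{rotations} of $\CP^n$ are the maps
\[
R_\alpha[z_0:z_1:\dots:z_n]=[z_0:e^{2\pi i\alpha_1}z_1:\dots:e^{2\pi i\alpha_n}z_n],\qquad \alpha\in\T^n .
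\]
A \emph{pseudo-rotation} is a Hamiltonian diffeomorphism with exactly $n+1$ periodic points, all of them fixed. The differences between the actions of these points form its \emph{rotation vector} in $\T^n$, see Definition \ref{D:rot}.

The conjugation method of Anosov and Katok \cite{AK,LS} produces pseudo-rotations with complicated dynamics, for instance ergodic ones, as limits of conjugates of rotations. This raises two questions, compare \cite{BZ,JS,LS}. Does every pseudo-rotation arise in this way? And does the presence of a pseudo-rotation force the manifold to have the symmetry from which the method starts? Bramham and Zhang \cite{BZ} answered the first question on the annulus for a generic rotation number. We treat both questions in all dimensions, on the following class of manifolds.

\begin{defi}
A closed symplectic manifold $(M^{2n},\omega)$ is a \emph{quantum projective space} if it is simply connected, $H^*(M;\Z)\cong\Z[x]/(x^{n+1})$ with $x=[\omega]$, its first Chern class is $(n+1)x$, and the $(n+1)$-st power of $x$ in rational quantum cohomology is nonzero.
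\end{defi}

The basic example is $\CP^n$, and we know of no classification for $n\ge3$. Pseudo-rotations of $M$ and their rotation vectors are defined as on $\CP^n$. We fix a real-analytic structure on $M$ in which $\omega$ is analytic; one always exists \cite{KL}. A map $f:M\to M$ is \emph{Gevrey} if in analytic charts $\|D^rf\|\le C^{r+1}(r!)^\sigma$ for all $r$, with some constants $C$ and $\sigma$. This class contains the analytic maps and admits bump functions. Put
\begin{align*}
F^\infty_M(\alpha)&:=\{\text{smooth pseudo-rotations of $M$ with rotation vector }\alpha\},\\
F^{\mathrm{Gev}}_M(\alpha)&:=\{f\in F^\infty_M(\alpha)\mid f\text{ is Gevrey}\},\\
O^\infty_M(\alpha)&:=\{hR_\alpha h^{-1}\mid h:\CP^n\to M\text{ is a symplectomorphism}\}.
\end{align*}
Closures are taken in the $C^\infty$-topology. The main result is:

\begin{thm}\label{T:main}
For every quantum projective space $M^{2n}$, in particular for $M=\CP^n$, there is a residual set $\cA\subset\T^n$ such that
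\[
F^{\mathrm{Gev}}_M(\alpha)\subset\overline{O^\infty_M(\alpha)}\qquad\text{for all }\alpha\in\cA .
\]
\end{thm}

No symmetry of $M$ is assumed here, so the theorem also identifies the manifold.

\begin{corollary}\label{C:rigid}
If a quantum projective space carries a Gevrey pseudo-rotation with rotation vector in $\cA$, then it is symplectomorphic to $\CP^n$.
\end{corollary}
\begin{proof}
By Theorem \ref{T:main} the set $O^\infty_M(\alpha)$ is not empty.
\end{proof}

For maps that are only smooth we prove the following. Write $\|\alpha\|:=\max_i d(\alpha_i,\Z)$. As in \cite{GG,JS}, call $\alpha$ \emph{exponentially Liouville} if for every $c>0$ there is $q\in\N$ with $\|q\alpha\|<e^{-cq}$. Such vectors form a residual set.

\begin{thm}\label{T:smooth}
\leavevmode
\begin{enumerate}
\item On any quantum projective space, every smooth pseudo-rotation with exponentially Liouville rotation vector is a $C^\infty$-limit of Hamiltonian diffeomorphisms of finite order.
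\item For $M=\CP^n$ with $n\le2$, we have $F^\infty_M(\alpha)\subset\overline{O^\infty_M(\alpha)}$ for all $\alpha$ in a residual subset of $\T^n$.
\end{enumerate}
\end{thm}

\begin{rema}
We do not prove Theorem \ref{T:main} for merely smooth maps when $n\ge3$. The Gevrey hypothesis is needed only in Section \ref{S:circle}, where the number of derivatives used grows with the order of the map. The set $\cA$ comes from a compactness argument and is not explicit. We obtain nothing for Diophantine rotation vectors, even when $n=1$.
\end{rema}

\subsection{Related literature}

\subsubsection{Approximation in dimension two}
Bramham \cite{B1} showed that each pseudo-rotation of the disc is a $C^0$-limit of periodic maps. The closest predecessor of Theorem \ref{T:main} is \cite{BZ}, where $C^\infty$-approximation by conjugates of $R_\alpha$ is proved on the annulus for generic $\alpha$. That paper also reports an announcement of Avila and Krikorian covering all non-Brjuno numbers. The case $n=1$ of our results is the analogue of \cite{BZ} on the sphere, and we claim no novelty for it.

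From \cite{BZ} we take the overall plan: approximate by a periodic map, conjugate it to a rational rotation, move the angle back to $\alpha$, and intersect countably many open dense conditions. The conjugacy in \cite{BZ} is built from Brouwer curves and renormalization, which are not available in higher dimensions.

\subsubsection{Rigidity on $\CP^n$}
Ginzburg and G\"urel \cite{GG} proved that a pseudo-rotation of $\CP^n$ with exponentially Liouville mean index vector has iterates converging to the identity in $C^0$. This extends a theorem of Bramham \cite{B2} on the disc. Joksimovi\'c and Seyfaddini \cite{JS} gave another proof through a H\"older inequality for the spectral norm, inspired by \cite{AFLXZ}. Our Lemma \ref{L:sqrt} is a version of these estimates. We know of no earlier result that approximates arbitrary pseudo-rotations by rotations, or by periodic maps, in a dimension greater than two.

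\subsubsection{Pseudo-rotations and circle actions}
Le Roux and Seyfaddini \cite{LS} point out that no pseudo-rotation is known on a manifold without a circle action. Pseudo-rotations are known to force the existence of holomorphic spheres \cite{CGG,Sh}, on all closed symplectic manifolds by recent work of Bai, Shelukhin, Wilkins and Xu \cite{BSWX}. Corollary \ref{C:rigid} obtains the action itself, under stronger hypotheses.

\subsubsection{Averaging and linearization}
Three of our tools adapt classical ideas. That an analytic map near the identity is a flow up to an exponentially small error goes back to Neishtadt \cite{N}. We use polynomial interpolation of orbits for this, as Gelfreich and Vieiro \cite{GV} do, with Gevrey norms similar to those of \cite{MaS}. The correction of almost actions by repeated averaging follows \cite{GKR,Ka,Z}. Proposition \ref{P:linear} is an equivariant form of a theorem of Delzant \cite{De}. We prove the versions that we need.

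\subsection{Outline of the construction}
Consider pseudo-rotations in a compact family whose rotation vectors tend to a rational vector. Every limit map has finite order (Section \ref{S:small}). Suppose that all these limits are close to conjugates of the rational rotation. By compactness finitely many conjugacies suffice, and they also serve for all nearby rotation vectors. So it is enough to treat a dense set of rational vectors.

For $n\le2$ every symplectomorphism of $\CP^n$ of finite order is conjugate to a rotation. No such theorem is available for $n\ge3$, and this is the main difficulty. We overcome it by choosing rational vectors with two scales,
\[
\beta'=\beta+\frac{\be}{qN},\qquad q\beta=0,\qquad \be:=(0,\dots,0,1),\qquad N\gg q .
\]
If $g$ is a limit map at $\beta'$, then $g^q$ has order $N$ and lies within $N^{-1+\eta}$ of the identity, for any fixed $\eta>0$. Its $N$ iterates therefore have derivatives of size at most $\exp(CN^{2\eta})$.

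Gevrey regularity lets us interpolate between these iterates, with an error $\exp(-N^{4\eta})$ in the group law. The error beats every power of the growth. Hence the interpolation can be corrected to a true symplectic action of $\Z/q\times\T$ (Sections \ref{S:almost} and \ref{S:circle}).

The direction $\be$ is chosen so that the Hamiltonian of the circle has just two critical sets, a point and a hypersurface. This forces $M$ to be $\CP^n$ and the whole action to be linear (Section \ref{S:linear}). The pieces are assembled in Section \ref{S:approx}.

\section{Preliminaries}

In Sections \ref{S:almost} and \ref{S:circle}, $(M,\omega)$ may be any closed connected real-analytic symplectic manifold. Elsewhere it is a quantum projective space. We embed $M$ analytically in some $\R^d$ and write $\Pi$ for the nearest point retraction of a tubular neighborhood, which is analytic.

\subsection{$C^r$ measurements}
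Let $\|\cdot\|_r$ be the $C^r$-norm on $M$ in a fixed finite atlas. Maps to $M$ are regarded as maps to $\R^d$. For a diffeomorphism put $[\varphi]_r:=2+\|\varphi\|_r+\|\varphi^{-1}\|_r$. We use the standard interpolation and tame estimates, see \cite[II.2]{Ha}: for $1\le k\le l$,
\begin{align}
\|u\|_k&\le C\|u\|_0^{1-k/l}\|u\|_l^{k/l},\label{E:interp}\\
\|u\circ v\|_k&\le C(1+\|v\|_1)^k\big(\|u\|_k+\|u\|_1\|v\|_k\big),\qquad
\|\varphi^{-1}\|_k\le [\varphi]_1^{C}\|\varphi\|_k .\label{E:tame}
\end{align}
The constants depend only on $M$, $k$ and $l$.

\subsection{Gevrey measurements}
Fix $\sigma>1$. For a smooth map $u$ between Euclidean spaces let $|u|_r$ be the supremum of the norm of the $r$-linear map $D^ru$. Set
\[
\langle u\rangle'_\rho:=\sum_{r\ge1}\frac{|u|_r\,\rho^r}{(r!)^\sigma},\qquad
\langle u\rangle_\rho:=|u|_0+\langle u\rangle'_\rho .
\]

\begin{lemma}\label{L:gevrey}
\leavevmode
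\begin{enumerate}
\item $\langle u\cdot v\rangle_\rho\le\langle u\rangle_\rho\langle v\rangle_\rho$ for any bilinear product of norm at most $1$.
\item $\langle u\circ v\rangle'_\rho\le\langle u\rangle'_{\rho'}$, where $\rho'=\langle v\rangle'_\rho$.
\item If $\rho_0/2\le\rho<\rho'\le\rho_0$, then $\langle Du\rangle_\rho\le C(\rho'-\rho)^{-\sigma}\langle u\rangle_{\rho'}$, with $C=C(\rho_0,\sigma)$.
\item Given $\rho>0$ and $p\in\N$, there is $\rho_0>0$ such that $\langle u\rangle_{\rho_0}\le 2\,|u|_0^{1-1/p}\langle u\rangle_\rho^{1/p}$ for all $u$ defined on $\R^d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (1) is Leibniz's rule. For (2), the formula of Fa\`a di Bruno gives
\[
\frac{|u\circ v|_r}{r!}\le\sum_{k\ge1}\frac{|u|_k}{k!}\sum_{r_1+\dots+r_k=r,\ r_i\ge1}\ \prod_i\frac{|v|_{r_i}}{r_i!}.
\]
Divide by $(r!)^{\sigma-1}$ and use $k!\,r_1!\cdots r_k!\le r!$. Item (3) follows from $|Du|_r=|u|_{r+1}$ and $(r+1)^\sigma(\rho/\rho')^r\le C(\rho'-\rho)^{-\sigma}$.

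For (4), Kolmogorov's inequality on lines and polarization give $|u|_r\le C^r|u|_0^{1-1/p}|u|_{pr}^{1/p}$ with an absolute constant $C$. Since $(pr)!\le p^{pr}(r!)^p$, this is at most $|u|_0^{1-1/p}\langle u\rangle_\rho^{1/p}(Cp^\sigma/\rho)^r(r!)^\sigma$. Take $\rho_0=\rho/(2Cp^\sigma)$.
\end{proof}

A family of maps defined on open sets is \emph{Gevrey bounded} if $|u|_r\le C^{r+1}(r!)^\sigma$ for all $r$, with one constant $C$. The proofs of (1)--(3) show that this property is preserved by products, compositions and differentiation.

For an integer $L\ge2$, let $\cK_L$ be the set of maps $M\to M$ that have an extension $u:\R^d\to\R^d$ with $\langle u\rangle_{1/L}\le L$ for the exponent $\sigma=L$. These sets increase with $L$, and they are compact in the $C^\infty$-topology by the Arzel\`a--Ascoli theorem. Every Gevrey map $f$ lies in one of them: extend it by $\chi\cdot(f\circ\Pi)$, with a Gevrey cut-off function $\chi$.

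\subsection{Actions and rotation vectors}
Our sign convention is $i_{X_H}\omega=-dH$. Let $x,y$ be fixed points of a symplectomorphism $f$, and let $\gamma$ be a path from $x$ to $y$. Define
\[
\act_f(x,y):=\int_\Sigma\omega\ \in\T,\qquad\text{where }\partial\Sigma=\gamma-f(\gamma).
\]
This does not depend on the choices, because $M$ is simply connected and $[\omega]$ is integral. It is invariant under conjugation, and $\act_f(x,z)=\act_f(x,y)+\act_f(y,z)$. The following properties come from Stokes' theorem.
\begin{enumerate}
\item[(A1)] $\act_{fg}=\act_f+\act_g$ at common fixed points. Also $\act_f(x,y)=0$ if $x$ and $y$ are joined by a path of fixed points.
\item[(A2)] If $f$ is the time-one map of $H$, then $\act_f(x,y)$ is the Hamiltonian action of $y$ minus that of $x$, modulo $1$. For the time-$t$ map of an autonomous $K$ and critical points $x,y$, it equals $t(K(y)-K(x))$.
\item[(A3)] Suppose $[f]_1,[g]_1\le A$ and $\|f-g\|_0\le\epsilon$. If $x',y'$ are fixed points of $g$ within $\epsilon$ of $x,y$, then $\|\act_f(x,y)-\act_g(x',y')\|\le CA^2\epsilon$.
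\end{enumerate}

\begin{defi}\label{D:rot}
A pseudo-rotation $f$ \emph{has rotation vector} $\alpha\in\T^n$ if its fixed points can be labelled $x_0,\dots,x_n$ so that $\act_f(x_0,x_i)=\alpha_i$ for all $i$.
\end{defi}

Then $f^k$ is a pseudo-rotation with rotation vector $k\alpha$. At the coordinate points of $\CP^n$, the action differences of $R_\alpha$ are the $\alpha_i$. We call $\beta\in\T^n$ \emph{regular} if $0,\beta_1,\dots,\beta_n$ are pairwise distinct.

\subsection{Spectral invariants}
Let $\su\in H_{2n-2}(M)$ be dual to $[\omega]$. For degree reasons, the quantum powers of $\su$ satisfy $\su^n=[\mathrm{pt}]$ and $\su^{n+1}=\lambda T[M]$, where $T$ is the Novikov variable. By hypothesis $\lambda\ne0$.

To a nonzero quantum homology class $a$ and a Hamiltonian $H$, Floer theory assigns a number $c(a,H)$. It has the following properties, see \cite[\S12.4]{MS}, \cite{GG} and \cite{U}. Here $H\natural F$ generates the flow of $F$ followed by that of $H$, and $c(a,H\natural0)=c(a,H)$.
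\begin{enumerate}
\item[(S1)] $c(a,H)$ is the action of a capped $1$-periodic orbit, and it is continuous in $H$.
\item[(S2)] $c(a*b,H\natural F)\le c(a,H)+c(b,F)$.
\item[(S3)] $c(\lambda Ta,H)=c(a,H)-1$, and $c(\su,0)=0$.
\item[(S4)] $c([\mathrm{pt}],F)=\min F$ if $F$ is autonomous and its $C^2$-norm is below a constant depending only on $M$.
\end{enumerate}

\section{Iterates close to the identity}\label{S:small}

We first bound the displacement by the square root of the rotation vector. On $\CP^n$ this is essentially contained in \cite{GG,JS}.

\begin{lemma}\label{L:sqrt}
There is $C=C(M)$ such that every $f\in F^\infty_M(\alpha)$ satisfies
\[
\|f-\id\|_0\le C\,[f]_1\,\|\alpha\|^{1/2}.
\]
\end{lemma}
\begin{proof}
We may assume $2\|\alpha\|<1/(n+1)$. Let $H$ generate $f$, and put $c_j:=c(\su^j,H)$ for $j\ge0$. By (S2) and (S3), $c_j$ is non-increasing and $c_{j+n+1}=c_j-1$. So the gaps $c_{j-1}-c_j$, for $1\le j\le n+1$, are non-negative and sum to $1$. By (S1) and (A2), each gap is within $2\|\alpha\|$ of an integer. The largest gap is at least $1/(n+1)$, hence at least $1-2\|\alpha\|$. For the corresponding $j$,
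\begin{equation}\label{E:gap}
c_j-c_{j+n}=1-(c_{j-1}-c_j)\le2\|\alpha\| .
\end{equation}

The map $f$ displaces a Darboux ball $B$ of radius $s=C_1^{-1}\|f-\id\|_0/[f]_1$, centered at a point of maximal displacement. Choose an autonomous $F\le0$ supported in $B$, small enough for (S4), with $\min F=-C_2^{-1}s^2$. The constants $C_1,C_2$ depend only on $M$.

For $0\le t\le1$, the time-one map of $H\natural tF$ has the same fixed points as $f$, with the same actions, since none of them lies in $B$. These actions form a discrete set. By (S1), $c(\su^{j+n},H\natural tF)$ is therefore independent of $t$. Now (S2) and (S4) give
\[
c_{j+n}=c(\su^j*[\mathrm{pt}],H\natural F)\le c_j-C_2^{-1}s^2 .
\]
Together with \eqref{E:gap} this gives $s^2\le2C_2\|\alpha\|$.
\end{proof}

The exponent $1/2$ is too small for Section \ref{S:circle}. On compact families it can be raised almost to $1$.

\begin{lemma}\label{L:linear}
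Given $L$, $q\in\N$ and $\eta>0$, there is $C$ such that every $f\in\cK_L\cap F^\infty_M(\alpha)$ satisfies $\|f^q-\id\|_0\le C\|q\alpha\|^{1-\eta}$.
\end{lemma}
\begin{proof}
We may assume that $\|q\alpha\|$ is small. By Lemma \ref{L:sqrt} and \eqref{E:interp}, $f^q$ is then $C^1$-close to the identity. In a Weinstein neighborhood of the diagonal in $M\times M$, its graph is the graph of a small closed $1$-form. This form is $dS$ for some function $S$ with $\min S=0$. The function $S$ is bounded in every $C^l$, uniformly in $f$, and $\|f^q-\id\|_0\le C\|dS\|_0$.

The points $x,y$ where $S$ is minimal and maximal are fixed by $f^q$. By Stokes' theorem, $\osc S=S(y)-S(x)$ equals $\pm\act_{f^q}(x,y)$ modulo $1$. Since $\osc S<1/2$, it follows that $\osc S\le2\|q\alpha\|$. Now \eqref{E:interp} gives $\|dS\|_0\le C_l\|q\alpha\|^{1-1/l}$ for every $l$.
\end{proof}

Let $\cG_L(\beta)$ be the set of $C^\infty$-limits of sequences $f_j\in\cK_L\cap F^\infty_M(\alpha^{(j)})$ with $\alpha^{(j)}\to\beta$. Passing to the limit in Lemma \ref{L:linear} and in (A3) gives:

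\begin{lemma}\label{L:limits}
Every $g\in\cG_L(\beta)$ is a symplectomorphism in $\cK_L$. It has fixed points $x_0,\dots,x_n$ with $\act_g(x_0,x_i)=\beta_i$, and
\[
\|g^q-\id\|_0\le C(L,q,\eta)\,\|q\beta\|^{1-\eta}\qquad\text{for all }q\in\N,\ \eta\in(0,1).
\]
In particular $g^k=\id$ whenever $k\beta=0$.
\end{lemma}

\section{From almost actions to actions}\label{S:almost}

Let $\Gamma$ be a compact abelian Lie group with Haar probability measure $d\tau$. For a continuous map $a:\Gamma\to\diff^\infty(M)$ put
\[
A_k(a):=\sup_\theta\,[a(\theta)]_k,\qquad
\epsilon(a):=\sup_{\theta,\tau}\|a(\theta+\tau)-a(\theta)\circ a(\tau)\|_0 .
\]
What matters below is that the admissible error is a fixed negative power of the size of $a$.

\begin{prop}\label{P:almost}
For each $r\in\N$ there are $r_*>r$ and $C$, depending only on $M$ and $r$, with the following property. Suppose that each $a(\theta)$ preserves the class $[\omega]$, and that
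\[
A_{r_*}(a)\le A,\qquad \epsilon(a)\le\epsilon,\qquad\sup_\theta\|a(\theta)^*\omega-\omega\|_0\le\epsilon,\qquad 0<\epsilon\le A^{-C}.
\]
Then there is a smooth symplectic action $b$ of $\Gamma$ with $\|b(\theta)-a(\theta)\|_r\le\epsilon^{1/C}$ for all $\theta$. Moreover, each point fixed by all $a(\theta)$ is within $\epsilon^{1/C}$ of a point fixed by all $b(\theta)$.
\end{prop}
\begin{proof}
Take $r_*=4r+10$. The letter $c$ denotes constants depending only on $M$, and $c_k$ denotes constants that also depend on $k$. They may change from line to line.

\smallskip
\textbf{Step 1: One averaging.} In this step abbreviate $A_k=A_k(a)$ and $\epsilon=\epsilon(a)$, and assume $\epsilon\le A_2^{-c}$ with $c$ large. Define
\[
v_{\theta,\tau}:=a(\theta+\tau)\circ a(\tau)^{-1},\qquad\bar v_\theta:=\int_\Gamma v_{\theta,\tau}\,d\tau,\qquad a'(\theta):=\Pi\circ\bar v_\theta .
\]
We claim that $a'$ takes values in $\diff^\infty(M)$ and that
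\begin{equation}\label{E:step}
\|a'(\theta)^{\pm1}-a(\theta)^{\pm1}\|_0\le A_2^c\,\epsilon,\qquad
\epsilon(a')\le A_2^c\,\epsilon^{3/2},\qquad
A_k(a')\le A_2^{c_k}A_k .
\end{equation}

We have $\|v_{\theta,\tau}-a(\theta)\|_0\le\epsilon$. By \eqref{E:interp} and \eqref{E:tame}, it follows that
\begin{equation}\label{E:C1}
\|v_{\theta,\tau}-a(\theta)\|_1\le A_2^c\,\epsilon^{1/2}.
\end{equation}
The same bound holds for $a'(\theta)-a(\theta)$. Hence $a'(\theta)$ is a diffeomorphism with $[a'(\theta)]_1\le A_2^c$. The first inequality in \eqref{E:step} follows, and the third follows from \eqref{E:tame}.

For the second, integrate the Taylor expansion of $\Pi$ in the identity $\Pi\circ v_{\theta,\tau}=v_{\theta,\tau}$. This gives
\begin{equation}\label{E:proj}
\|a'(\theta)-\bar v_\theta\|_0\le c\,\epsilon^2 .
\end{equation}
Fix $x\in M$, and put $y_\tau:=v_{\theta',\tau}(x)$ and $y:=a'(\theta')(x)$. Then $|y_\tau-y|\le c\epsilon$, and $|\int(y_\tau-y)\,d\tau|\le c\epsilon^2$ by \eqref{E:proj}. The identity $v_{\theta+\theta',\tau}=v_{\theta,\theta'+\tau}\circ v_{\theta',\tau}$ and \eqref{E:C1} give
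\[
v_{\theta+\theta',\tau}(x)=v_{\theta,\theta'+\tau}(y)+D(a(\theta)\circ\Pi)(y)\,(y_\tau-y)+O(A_2^c\,\epsilon^{3/2}).
\]
Integrating over $\tau$ yields $\bar v_{\theta+\theta'}(x)=\bar v_\theta(y)+O(A_2^c\epsilon^{3/2})$. With \eqref{E:proj} this proves the claim. Note that a common fixed point of $a$ is also one of $a'$.

\smallskip
\textbf{Step 2: Iteration.} Return to the notation of the statement. Put $a_0=a$, $a_{j+1}=a_j'$ and $\epsilon_j=\epsilon^{(4/3)^j}$. We show by induction that $A_2(a_j)\le2A$ and $\epsilon(a_j)\le\epsilon_j$, provided $C$ is large.

Assume this up to $j$. By \eqref{E:step}, $\epsilon(a_{j+1})\le(2A)^c\epsilon_j^{3/2}\le\epsilon_{j+1}$, and $A_k(a_i)\le A^{ic_k}A_k(a)$ for $i\le j+1$. Interpolating between $C^0$ and $C^{2k}$ gives
\begin{equation}\label{E:cauchy}
\|a_{i+1}(\theta)^{\pm1}-a_i(\theta)^{\pm1}\|_k\le A^{(i+1)c_k}A_{2k}(a)^{1/2}\,\epsilon_i^{1/2},\qquad i\le j .
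\end{equation}
We have $(4/3)^i\ge(i+1)/2$. So for $k\le r_*/2$ and $C$ large, the right side is at most $2^{-i-2}\epsilon^{1/4}$. Taking $k=2$ closes the induction.

For every $k$, the right side of \eqref{E:cauchy} is summable in $i$. Thus $a_j$ converges uniformly to a continuous homomorphism $b_0:\Gamma\to\diff^\infty(M)$, and $\|b_0(\theta)-a(\theta)\|_{r_*/2}\le\epsilon^{1/4}$. A continuous action of a Lie group by smooth diffeomorphisms is smooth \cite[\S5.2]{MZ}.

\smallskip
\textbf{Step 3: The symplectic form.} The form $\bar\omega:=\int b_0(\theta)^*\omega\,d\theta$ is $b_0$-invariant and cohomologous to $\omega$. It satisfies $\|\bar\omega-\omega\|_0\le A^c\epsilon^{1/4}$ and $\|\bar\omega\|_{2r+4}\le A^{c_r}$. Hence $\|\bar\omega-\omega\|_{r+2}\le A^{c_r}\epsilon^{1/8}$.

Apply Moser's argument with the primitive of $\bar\omega-\omega$ given by Hodge theory. It yields a diffeomorphism $\varphi$ with $\varphi^*\bar\omega=\omega$ and $\|\varphi^{\pm1}-\id\|_{r+1}\le A^{c_r}\epsilon^{1/8}$. For $C$ large, the action $b(\theta):=\varphi^{-1}b_0(\theta)\varphi$ has all the required properties.
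\end{proof}

\section{Existence of a circle action}\label{S:circle}

This section contains the main step. It shows that a Gevrey map of large finite order, with almost the least possible displacement, is very close to an element of a circle action. We include a commuting root of the map in the statement. For $q,N\in\N$ put
\[
\Gamma:=\Z/q\times\T,\qquad\theta_0:=\Big(1,\frac1{qN}\Big)\in\Gamma .
\]
The element $\theta_0$ has order $qN$, and $q\theta_0=(0,1/N)$.

\begin{thm}\label{T:circle}
Fix $L\ge2$ and $q,r\in\N$, and put $\eta:=1/(32L)$. For all sufficiently large $N$ the following holds, with $\epsilon_N:=\exp(-N^\eta)$ and with $C$ independent of $N$. Let $g\in\cK_L$ be a symplectomorphism with
\[
g^{qN}=\id,\qquad\|g^q-\id\|_0\le N^{-1+\eta}.
\]
Then there is a smooth symplectic action $b$ of $\Gamma$ on $M$ such that:
\begin{enumerate}
\item $\|b(\theta_0)-g\|_r\le\epsilon_N$ and $\|b(0,1/N)-g^q\|_r\le\epsilon_N$;
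\item $\|b(0,t)-\id\|_1\le CN^{-1/4}$ for $0\le t\le1/N$;
\item each fixed point of $g$ is within $\epsilon_N$ of a point fixed by $\Gamma$.
\end{enumerate}
\end{thm}
\begin{proof}
We use the Gevrey exponent $\sigma=L$. All constants depend only on $M,L,q,r$, and $N$ is large in terms of these. Put
\[
\psi:=g^q,\qquad m:=\lfloor N^{4\eta}\rfloor,\qquad\text{so that }\ m^\sigma\le N^{1/8}.
\]

\textbf{Step 1: Smallness in a Gevrey norm.} Fix a Gevrey cut-off function $\chi:\R^d\to[0,1]$, supported in the domain of $\Pi$ and equal to $1$ near $M$. Define
\[
w:=\chi\cdot(\psi\circ\Pi-\Pi),\qquad\Psi:=\id+w:\R^d\to\R^d .
\]
Then $\Psi$ restricts to $\psi$ on $M$. The maps $w$ form a Gevrey bounded family, and $|w|_0\le N^{-1+\eta}$. Lemma \ref{L:gevrey}(4) with $p=1/\eta$ gives a constant $\rho_0>0$ such that
\begin{equation}\label{E:delta}
\langle w\rangle_{\rho_0}\le CN^{-(1-\eta)^2}\le\delta:=N^{-1+2\eta}.
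\end{equation}

\textbf{Step 2: Growth of the iterates.} For $\rho\le\rho_0$ we have $\langle\Psi\rangle'_\rho\le\rho(1+\delta/\rho_0)$. Put $\rho_*:=\rho_0\exp(-N\delta/\rho_0)$. By Lemma \ref{L:gevrey}(2) and induction, $\langle\Psi^j\rangle'_{\rho_*}\le\rho_0$ for $0\le j\le N$. Every power of $g$, positive or negative, has the form $\psi^jg^i$ with $0\le j<N$ and $0\le i<q$. Hence, with $r_*$ from Proposition \ref{P:almost},
\begin{equation}\label{E:growth}
[g^j]_{r_*}\le\exp(CN^{2\eta})\qquad\text{for all }j\in\Z .
\end{equation}

\textbf{Step 3: Finite differences.} Let $\Delta u:=u\circ\Psi-u=\int_0^1\big(Du\circ(\id+tw)\big)\cdot w\,dt$. Suppose $\rho_0/2\le\rho<\rho'\le\rho_0$ and $\rho'-\rho=\rho_0/(2m)$. This difference exceeds $2\delta$. By Lemma \ref{L:gevrey}(1)--(3) and \eqref{E:delta},
\[
\langle\Delta u\rangle_\rho\le\delta\,\langle Du\rangle_{\rho+\delta}\le C\delta m^\sigma\langle u\rangle_{\rho'}\le N^{-3/4}\langle u\rangle_{\rho'} .
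\]
Applying this $k-1$ times to $w$ gives
\begin{equation}\label{E:diff}
\langle\Delta^{k-1}w\rangle_{\rho_0/2}\le N^{-3k/4},\qquad1\le k\le m .
\end{equation}

\textbf{Step 4: Interpolation.} For $t\in\C$ define
\[
\Psi_t:=\id+\sum_{k=1}^m\binom tk\Delta^{k-1}w .
\]
Since $\Delta\,\id=w$, we have $\Psi_j=(1+\Delta)^j\id=\Psi^j$ for the integers $0\le j\le m$. If $|t|\le\sqrt N$ and $k\le m$, then $|\binom tk|\le(2\sqrt N)^k$. So \eqref{E:diff} gives
\begin{equation}\label{E:Psit}
\langle\Psi_t-\id\rangle_{\rho_0/2}\le4N^{-1/4},\qquad|t|\le\sqrt N .
\end{equation}
As $\Psi_t$ is holomorphic in $t$, Cauchy's estimates show that the maps
\begin{equation}\label{E:joint}
(\tau,y)\mapsto\Psi_{\tau\sqrt N}(y)-y\quad\text{on }(-\tfrac12,\tfrac12)\times\R^d
\end{equation}
form a Gevrey bounded family.

For $0\le t\le m$ put $\psi_t:=\Pi\circ\Psi_t|_M$. By \eqref{E:Psit} this is a diffeomorphism of $M$, and $\|\psi_t-\id\|_{r_*}\le CN^{-1/4}$. We have $\psi_j=\psi^j$ for the integers $0\le j\le m$. Each $\psi_t$ fixes the fixed points of $g$, because all $\Delta^{k-1}w$ vanish there.

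\smallskip
\textbf{Step 5: The group law.} We claim that for $s,t\in[0,1]$,
\begin{equation}\label{E:law}
\|\psi_s\psi_t-\psi_{s+t}\|_0\le e^{-m},\qquad\|g\psi_t-\psi_tg\|_0\le e^{-m},\qquad\|\psi_t^*\omega-\omega\|_0\le e^{-m}.
\end{equation}
Put $l:=\lfloor m/2\rfloor$. Let $E$ be a component of one of the three differences, evaluated at a point of $M$ and, for the third, on two unit tangent vectors. We regard $E$ as a function of $s,t\in[0,l]$. It vanishes when $s$ and $t$ are integers.

The function $E$ is built from \eqref{E:joint}, $g$, $\Pi$ and $\omega$ by boundedly many compositions, products and differentiations. So as functions of $(s/\sqrt N,t/\sqrt N)$, all such $E$ form a Gevrey bounded family. Therefore
\[
|\partial_s^lE|,\ |\partial_t^lE|\le C^{l+1}(l!)^\sigma N^{-l/2}\le N^{-l/4}.
\]
Newton's interpolation formula with nodes $0,\dots,l-1$ shows that any smooth $\phi:[0,l]\to\R$ satisfies
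\[
\sup_{[0,1]}|\phi|\le2^l\max_{0\le j<l}|\phi(j)|+\sup_{[0,l]}|\phi^{(l)}| .
\]
Here we used that $|\binom tk|\le1$ for $t\in[0,1]$. Apply this first in $t$, for each integer $s$, and then in $s$. We obtain $|E|\le(2^l+1)N^{-l/4}$ on $[0,1]^2$, and \eqref{E:law} follows.

\smallskip
\textbf{Step 6: The almost action.} Each element of $\Gamma$ can be written uniquely as $j\theta_0+(0,s/N)$ with $j\in\Z/qN$ and $s\in[0,1)$. Define
\[
a\big(j\theta_0+(0,s/N)\big):=\psi_s\circ g^j .
\]
This is continuous on $\Gamma$, because $\psi_0=\id$, $\psi_1=g^q$ and $q\theta_0=(0,1/N)$. By \eqref{E:growth}, $A_{r_*}(a)\le A:=\exp(CN^{2\eta})$.

Consider a product $\psi_sg^j\psi_tg^{j'}$ with $0\le j<qN$. By \eqref{E:law} we can move $g^j$ past $\psi_t$ one factor at a time, with a total $C^0$-error of at most $CNAe^{-m}$. We then replace $\psi_s\psi_t$ by $\psi_{s+t}$. If $s+t\ge1$, we further replace this by $\psi_{s+t-1}g^q$. Thus $\epsilon(a)\le CNAe^{-m}$. Likewise $\|a(\theta)^*\omega-\omega\|_0\le CA^2e^{-m}$, since $g$ is symplectic.

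Both errors are less than $\epsilon:=e^{-m/2}$. Since $m=\lfloor N^{4\eta}\rfloor$, this is smaller than any fixed negative power of $A$ once $N$ is large. Each $a(\theta)$ is isotopic to a power of $g$, so it preserves $[\omega]$. Proposition \ref{P:almost} now gives an action $b$ with $\|b(\theta)-a(\theta)\|_r\le\epsilon^{1/C}\le\epsilon_N$. Items (1)--(3) follow from the corresponding properties of $a$.
\end{proof}

\section{Linearization}\label{S:linear}

\begin{prop}\label{P:linear}
Let $q$ be prime, and let $b$ be a smooth symplectic action of $\Gamma=\Z/q\times\T$ on $M$. Let $K$ be a Hamiltonian generating $b(0,t)$. Suppose there are points $y_0,\dots,y_n$ fixed by $\Gamma$ such that
\[
K(y_0)=\dots=K(y_{n-1})=0,\qquad K(y_n)=1,\qquad\act_{b(1,0)}(y_0,y_i)=\beta_i,
\]
with $\beta$ regular. Then there is a symplectomorphism $h:\CP^n\to M$ with
\[
b(j,t)=h\,R_{j\beta+t\be}\,h^{-1}\qquad\text{for all }(j,t)\in\Gamma .
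\]
\end{prop}
\begin{proof}
\textbf{Step 1: The fixed set of the circle.} For a closed manifold $X$, let $B(X):=\dim H_*(X;\F_q)$. By the Smith inequality \cite[Chapter III]{Bre}, the fixed set of a finite $q$-group acting smoothly on $X$ has $B\le B(X)$. This also applies to a circle action, whose fixed set is that of the subgroup of order $q^k$ for large $k$. So the components $F$ of the fixed set of $\T$ satisfy $\sum_FB(F)\le n+1$.

Let $n_F$ be the number of points $y_i$ in $F$. By (A1), these points lie in different components of the fixed set of $b(1,0)$. If $n_F>0$, then $F$ is invariant under $b(1,0)$, and the Smith inequality gives $n_F\le B(F)$. Since $\sum_Fn_F=n+1$, we must have $n_F=B(F)\ge1$ for every $F$.

Hence the only critical values of $K$ are its minimum $0$ and its maximum $1$. The Hamiltonian of a circle action is a Morse--Bott function with connected level sets \cite{GS}. So the maximum set is one component $F$, with $B(F)=1$. It is closed and orientable, so it is the single point $p:=y_n$.

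The minimum set is a connected symplectic submanifold $Y$. The gradient flow of $K$ shows that $M\setminus Y$ is contractible and that $M\setminus\{p\}$ is homotopy equivalent to $Y$. Thus $H_{2n-2}(Y)\ne0$, and $\dim Y=2n-2$.

The circle acts freely outside $Y\cup\{p\}$. Indeed, suppose $b(0,1/k)$ fixes a point there, with $k\in\N$. It then fixes the gradient line through this point for an invariant metric, and this line joins $Y$ to $p$. By (A1) and (A2), $1/k=0$ in $\T$, so $k=1$.

\smallskip
\textbf{Step 2: An invariant primitive.} Put $\mu:=1-K$, and let $X$ be its Hamiltonian vector field. Since $M\setminus Y$ is contractible, $\omega$ has a primitive $\lambda$ on it. By averaging we make $\lambda$ invariant under $\Gamma$. Then $d(\lambda(X))=-i_X\omega=d\mu$. Evaluating at $p$ gives $\lambda(X)=\mu$.

We use the equivariant normal forms near $p$ and near $Y$ \cite{GS}. There is a Darboux chart at $p$ in which $\Gamma$ acts unitarily. By Step 1 all weights of $X$ equal $1$, so $\mu=\pi|z|^2$ in this chart. Let $\lambda_0=\frac12\sum(x_jdy_j-y_jdx_j)$ be the standard primitive.

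Let $P\to Y$ be the unit normal bundle, a principal circle bundle for the flow of $X$. Let $\vartheta$ be any $\Gamma$-invariant connection form on it, with $\vartheta(X)=1$. A neighborhood of $Y$ is equivariantly identified with a disc bundle in the associated line bundle. The complement of $Y$ in it is $P\times(1-\epsilon,1)$, with second coordinate $\mu$, and there
\[
\omega=\omega_Y+d\big((\mu-1)\vartheta\big),\qquad\omega_Y:=\omega|_Y .
\]
On a level $\mu=c$, the form $\lambda/c$ is another connection form, with curvature $(\omega_Y+(c-1)d\vartheta)/c$. The two curvatures are cohomologous on $Y$, so $[d\vartheta]=[\omega_Y]$. We may therefore choose $\vartheta$ with $d\vartheta=\omega_Y$, and then $\omega=d(\mu\vartheta)$.

The gradient flow identifies $P$ equivariantly with a small sphere around $p$. The form $\lambda-\mu\vartheta$ on $P\times(1-\epsilon,1)$ is closed and vanishes on $X$. Hence it is exact, also when $n=1$. Similarly $\lambda-\lambda_0$ is exact near $p$. Choose invariant primitives of these two forms, cut them off by functions of $\mu$, and subtract the differentials from $\lambda$. We obtain an invariant primitive of $\omega$ with
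\[
\lambda=\lambda_0\ \text{ near }p,\qquad\lambda=\mu\vartheta\ \text{ near }Y .
\]

\textbf{Step 3: The conjugacy.} Define the vector field $Z$ on $M\setminus Y$ by $i_Z\omega=\lambda$. It is $\Gamma$-invariant, and $d\mu(Z)=\lambda(X)=\mu$. It equals $z/2$ near $p$ and $\mu\,\partial_\mu$ near $Y$. Extending the Darboux chart along the flows of $z/2$ and $Z$ gives a $\Gamma$-equivariant diffeomorphism
\[
\Phi:\{z\in\C^n\mid\pi|z|^2<1\}\to M\setminus Y,\qquad\Phi^*\lambda=\lambda_0,\qquad\mu\circ\Phi=\pi|z|^2 .
\]
Near the boundary of the ball, $\Phi$ has the form
\[
\phi\times\id:\ S^{2n-1}\times(1-\epsilon,1)\to P\times(1-\epsilon,1),
\]
where $\phi$ is an isomorphism of principal circle bundles.

The same ball is the complement of a hyperplane in $\CP^n$, and this hyperplane has the normal form above with $P=S^{2n-1}$. The map $\phi$ induces an isomorphism of the associated line bundles. So $\Phi$ extends to a diffeomorphism $h:\CP^n\to M$. By continuity $h$ is symplectic, and it conjugates $b$ to an action by projective unitary maps induced from $\C^n$.

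After a unitary change of coordinates this action consists of rotations. The points $h^{-1}(y_i)$ have pairwise distinct actions for $h^{-1}b(1,0)h$. So this rotation has a regular vector, and the $h^{-1}(y_i)$ are the coordinate points. Permute the coordinates to put them in order. Comparing actions now gives $h^{-1}b(j,t)h=R_{j\beta+t\be}$.
\end{proof}

\section{Construction of approximants}\label{S:approx}

For a set $\cK$ of maps, $r\in\N$ and $\epsilon>0$, let $\cA(\cK,r,\epsilon)$ be the interior of the set of $\alpha\in\T^n$ with the following property:
\[
\text{for each }f\in\cK\cap F^\infty_M(\alpha)\text{ there is }f'\in O^\infty_M(\alpha)\text{ with }\|f-f'\|_r<\epsilon .
\]

\begin{thm}\label{T:dense}
For all $L\ge2$, $r\in\N$ and $\epsilon>0$, the open set $\cA(\cK_L,r,\epsilon)$ is dense in $\T^n$.
\end{thm}

The main theorem follows at once.

\begin{proof}[Proof of Theorem \ref{T:main}]
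By Theorem \ref{T:dense}, the set $\cA:=\bigcap_{L\ge2}\cA(\cK_L,L,1/L)$ is residual. Let $\alpha\in\cA$ and $f\in F^{\mathrm{Gev}}_M(\alpha)$. For all large $L$ we have $f\in\cK_L$, so $f$ is within $1/L$ of $O^\infty_M(\alpha)$ in the $C^L$-norm.
\end{proof}

We now prove Theorem \ref{T:dense}, and then Theorem \ref{T:smooth}.

\subsection{Changing the rotation vector}
Proposition \ref{P:linear} gives no bounds on the conjugacy $h$. Compactness makes such bounds unnecessary.

\begin{lemma}\label{L:net}
Let $\cK$ be bounded in $C^{r+1}$. Suppose $\beta\in\T^n$ has a neighborhood $V$ such that every pseudo-rotation in $\cK$ with rotation vector in $V$ is at $C^r$-distance less than $\epsilon/3$ from $O^\infty_M(\beta)$. Then $\beta\in\cA(\cK,r,\epsilon)$.
\end{lemma}
\begin{proof}
These pseudo-rotations form a precompact set in $C^r$. Choose a finite $\epsilon/3$-net $f_1,\dots,f_k$ in it, and choose $h_i$ with $\|f_i-h_iR_\beta h_i^{-1}\|_r<\epsilon/3$. For all $\alpha\in V$ close enough to $\beta$ and all $i$, we have $\|h_iR_\alpha h_i^{-1}-h_iR_\beta h_i^{-1}\|_r<\epsilon/3$. The triangle inequality gives the claim.
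\end{proof}

\subsection{Gevrey pseudo-rotations}
\begin{proof}[Proof of Theorem \ref{T:dense}]
Regular vectors of prime order are dense in $\T^n$. Fix such a vector $\beta$, of order $q$, and put $\beta':=\beta+\be/(qN)$. It suffices to show that $\beta'\in\cA(\cK_L,r,\epsilon)$ for all large $N$. Constants below are independent of $N$.

Let $g\in\cG_L(\beta')$, with fixed points $x_0,\dots,x_n$ as in Lemma \ref{L:limits}. We have $q\beta'=\be/N$. Apply that lemma with half of the exponent $\eta=1/(32L)$. It gives $g^{qN}=\id$ and, for large $N$, $\|g^q-\id\|_0\le N^{-1+\eta}$. Theorem \ref{T:circle} then provides an action $b$ of $\Gamma$, and points $y_i$ fixed by $\Gamma$ within $\epsilon_N$ of $x_i$.

Since $M$ is simply connected, the circle action $b(0,t)$ has a Hamiltonian $K$. Normalize it by $K(y_0)=0$, and put $k_i:=K(y_i)$. By (A2),
\[
\act_{b(0,t)}(y_0,y_i)=k_it\quad\text{in }\T .
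\]
Taking $t=1$ shows that $k_i\in\Z$. By Theorem \ref{T:circle}(2) and (A3), $\|k_it\|\le CN^{-1/4}$ for all $t\in[0,1/N]$. By continuity in $t$, this means $|k_i|/N\le CN^{-1/4}$. On the other hand, Theorem \ref{T:circle}(1) and (A3) give
\[
\Big\|\frac{k_i}N-\frac{\be_i}N\Big\|\le C\epsilon_N .
\]
As $N\epsilon_N\to0$, we conclude that $k_i=\be_i$ for large $N$.

Next, $b(1,0)=b(\theta_0)\circ b(0,-1/(qN))$. By (A1), (A3) and Theorem \ref{T:circle}(1), the number $\act_{b(1,0)}(y_0,y_i)$ is within $C\epsilon_N$ of $\beta_i'-\be_i/(qN)=\beta_i$. Both numbers lie in $\frac1q\Z/\Z$, so they are equal.

Proposition \ref{P:linear} now shows that $b(\theta_0)\in O^\infty_M(\beta')$. Thus for large $N$, every $g\in\cG_L(\beta')$ is at $C^r$-distance at most $\epsilon_N<\epsilon/6$ from $O^\infty_M(\beta')$.

Fix such an $N$. Since $\cK_L$ is compact, $\beta'$ has a neighborhood $V$ such that every pseudo-rotation in $\cK_L$ with rotation vector in $V$ is within $\epsilon/6$ of $\cG_L(\beta')$ in $C^r$. If $\cG_L(\beta')$ is empty, this means that there are no such pseudo-rotations. Lemma \ref{L:net} completes the proof.
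\end{proof}

\subsection{Smooth pseudo-rotations}
\begin{proof}[Proof of Theorem \ref{T:smooth}]
Fix $r\in\N$, and let $r_*$ be as in Proposition \ref{P:almost}. Let $f\in F^\infty_M(\alpha)$ with $[f]_{r_*}\le L$, and let $q\ge2$. Define $a:\Z/q\to\diff^\infty(M)$ by $a(j):=f^j$ for $0\le j<q$. By \eqref{E:tame} and Lemma \ref{L:sqrt} applied to $f^q$,
\begin{equation}\label{E:cyclic}
A_{r_*}(a)\le e^{C'q},\qquad\epsilon(a)\le\|f^q-\id\|_0\le e^{C'q}\|q\alpha\|^{1/2},
\end{equation}
where $C'$ depends only on $M$, $r$ and $L$.

(1) Let $\alpha$ be exponentially Liouville. For every $c$ there is $q$ with $\|q\alpha\|<e^{-cq}$, and by doubling $q$ we may assume $q\ge2$. For large $c$, \eqref{E:cyclic} allows us to apply Proposition \ref{P:almost}. The resulting symplectomorphism $g:=b(1)$ has finite order, and $\|g-f\|_r\to0$ as $c\to\infty$. The map $gf^{-1}$ is then $C^1$-close to the identity, and $H^1(M;\R)=0$. So $g$ is Hamiltonian. Since $r$ is arbitrary, (1) follows.

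(2) Let $\cK(r,L):=\{f\mid[f]_{r_*}\le L\}$. Let $\beta$ be a regular rational vector, of order $q$. By \eqref{E:cyclic} and Proposition \ref{P:almost}, each $f\in\cK(r,L)\cap F^\infty_M(\alpha)$ with $\alpha$ near $\beta$ is $C^r$-close to a symplectomorphism $g$ with $g^q=\id$. Moreover $g$ has fixed points $y_i$ close to those of $f$. These distances tend to $0$ as $\alpha\to\beta$, uniformly in $f$. By (A1) and (A3), $\act_g(y_0,y_i)$ lies in $\frac1q\Z/\Z$ and is close to $\beta_i$. So it equals $\beta_i$.

For $n\le2$, a finite cyclic group of symplectomorphisms of $\CP^n$ with a fixed point is conjugate, by a symplectomorphism, to a subgroup of $PU(n+1)$. For $n=1$ this is classical, see \cite[Appendix B]{CK}. For $n=2$ it is a theorem of Chen \cite[Theorem 2.5]{Ch}. Comparing actions as at the end of Section \ref{S:linear} gives $g\in O^\infty_M(\beta)$.

By Lemma \ref{L:net}, the open set $\cA(\cK(r,L),r,1/L)$ contains every regular rational vector, so it is dense. The intersection of these sets over all $r,L\in\N$ is the required residual set.
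\end{proof}

\end{document}
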